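\documentclass[a4paper]{amsart}
\usepackage{amssymb,booktabs,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\tB}{\widetilde{B}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Hs}{H^{\mathrm{s}}}
\newcommand{\Hc}{H^{\mathrm{c}}}
\newcommand{\Hu}{H^{\mathrm{u}}}

\title[Codimension-two Anosov diffeomorphisms]{Codimension-two Anosov diffeomorphisms of fibered manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Smale's classification problem for transitive Anosov diffeomorphisms whose stable or unstable bundle has rank two. Such a diffeomorphism is topologically conjugate to an infranilmanifold automorphism if and only if a finite cover of the manifold fibers over the circle. We assume no pinching, no regularity of the invariant bundles and no asphericity. As a consequence, a closed $5$-manifold that fibers over the circle carries no transitive Anosov diffeomorphism unless it is homeomorphic to a flat manifold.
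\end{abstract}

\maketitle

\section{Introduction}

Uniform hyperbolicity is an open condition on a dynamical system, yet it appears to force an algebraic structure on the underlying manifold. For expanding maps this is a theorem: by the work of Shub, Franks and Gromov~\cite{Shub,Franks,Gromov}, they are all conjugate to affine maps of infranilmanifolds. The invertible case was raised by Smale~\cite{Smale} in 1967. The conjecture is that every Anosov diffeomorphism is \emph{algebraic}, that is, topologically conjugate to a hyperbolic affine automorphism of an infranilmanifold. See~\cite{Spatzier} for a recent account.

Franks and Newhouse~\cite{Franks,Newhouse} proved the conjecture when one of the invariant bundles has rank one. Beyond that case, the known classifications rely on strong extra input. Franks and Manning~\cite{Franks,Manning} assume that the manifold is already an infranilmanifold, Brin and Manning~\cite{BrinManning} that the spectrum is pinched, and Hammerlindl~\cite{Hammerlindl} that there is a global product structure with polynomial bounds. For rank two, Ghys~\cite{Ghys} treated transitive holomorphic diffeomorphisms; see also~\cite{Zhang}. A second line of work rules out particular manifolds. Hirsch~\cite{Hirsch} showed that no root of unity is an eigenvalue on $H^1$ when all infinite cyclic covers have finite-dimensional rational homology, which excludes certain mapping tori. Further families were excluded in~\cite{RuelleSullivan,GogolevHertz,GogolevLafont,Neofytidis}.

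Here we consider Anosov diffeomorphisms of \emph{codimension two}, meaning that the stable or the unstable bundle has rank two. We solve the transitive case of Smale's problem on all mapping tori, with arbitrary fiber and monodromy. A manifold is said to \emph{fiber over the circle} if it is homeomorphic to the mapping torus of a homeomorphism of a closed manifold.

\begin{theorem}\label{thm:main}
Let $f$ be a transitive $C^1$ Anosov diffeomorphism of codimension two of a closed connected manifold $M$. The following are equivalent.
\begin{enumerate}
\item $f$ is algebraic.
\item A finite cover of $M$ fibers over the circle.
\item Some finite cover of $M$, on which the rank-two invariant bundle is orientable, has an infinite cyclic cover whose second real homology is finite-dimensional.
\end{enumerate}
\end{theorem}

Unlike in codimension one, non-toral nilmanifolds do occur here, as shown by Der\'e~\cite{Dere}. In dimension five every Anosov diffeomorphism has codimension one or two, so Theorem~\ref{thm:main} classifies all transitive Anosov diffeomorphisms of fibered $5$-manifolds; see Section~\ref{sec:without}.

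The proof builds global coordinates on the unstable leaves, which we take to be planes. First, we twist the Ruelle--Sullivan current by a generic real character of the fundamental group. The fibration makes the twisted current exact. This gives a function $y$ on the universal cover, constant along stable leaves, which satisfies a weighted isoperimetric inequality on every unstable leaf. The inequality forbids deep local extrema of $y$, and a counting argument then forbids deep saddles.

The second coordinate comes from comparing two primitives of one $2$-form, which decay as $y\to+\infty$ and as $y\to-\infty$ respectively. Their difference is a closed $1$-form, and we show that its integral bounds the distance between two points of a level set of $y$. With both coordinates in hand, stable holonomy cannot escape to infinity, and the fundamental group acts by unipotent transformations.

Table~\ref{tab} compares the result with the classical one. We do not prove the full conjecture in codimension two. Transitivity is assumed, and for transitive diffeomorphisms Theorem~\ref{thm:main} reduces the conjecture to a question about the manifold alone: must it have a finite cover that fibers over the circle?

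\begin{table}[ht]
\centering
\caption{The classification in codimensions one and two.}
\label{tab}
\begin{tabular}{lll}
\toprule
 & Codimension one & Codimension two\\
\midrule
Hypotheses & none & transitive, virtually fibered\\
Models & tori & infranilmanifolds\\
\bottomrule
\end{tabular}
\end{table}

\section{Preliminaries}

We write $\tM$ for the universal cover of $M$ and $\Gamma$ for its deck group. We fix a lift of $f$ to $\tM$, again called $f$, and a Riemannian metric on $M$. Leaves are taken in $\tM$ unless stated otherwise. The distance along a leaf is $d$, the ball in the unstable leaf $W^u(x)$ is $B(x,r)$, and the ball in $\tM$ is $\tB(x,r)$. The letters $C$ and $c$ denote positive constants that may change from line to line.

\subsection{The invariant foliations}

We use the following standard facts; see~\cite{KatokHasselblatt,Franks}.

\begin{itemize}
\item[(A1)] Stable and unstable leaves, in $M$ and in $\tM$, are complete $C^1$ immersed Euclidean spaces. Two points at distance $d$ on a stable (unstable) leaf are brought within distance $1$ by $f^n$ (by $f^{-n}$), with $0\le n\le C\log(2+d)$. Hence leafwise balls of radius $r\geq1$ have volume at most $Cr^C$. Balls of a fixed radius have volume bounded below.
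\item[(A2)] For each $r$ there are $\varepsilon,r'>0$ such that, if $x,x'\in\tM$ are $\varepsilon$-close, local stable holonomy embeds $B(x,r)$ in $B(x',r')$, continuously in all variables. This is the local product structure conjugated by a power of $f$.
\item[(A3)] If $f$ is transitive, every stable and every unstable leaf of $M$ is dense. Given a finite cover of $M$, some iterate of $f$ lifts to it, and the lift is transitive.
\end{itemize}

\subsection{Algebraic Anosov diffeomorphisms}

\begin{definition}
The diffeomorphism $f$ has \emph{global product structure} if there is a homeomorphism $W^u(x)\times W^s(x)\to\tM$ taking the two product foliations to the unstable and stable foliations.
\end{definition}

We will recognize algebraic diffeomorphisms by the following result, which Nekrashevych proved for all connected, locally connected Smale spaces.

\begin{proposition}[\cite{Nekrashevych}]\label{prop:recognition}
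An Anosov diffeomorphism of a closed connected manifold with virtually nilpotent fundamental group is algebraic if it has global product structure.
\end{proposition}

\subsection{Functions with polynomial periods}

Let $\cV$ be a finite-dimensional space of continuous functions on $\tM$ that are constant along stable leaves. Assume that $\cV$ contains the constants and is invariant under composition with $f$ and with $\Gamma$. Set
\[
\cF=\{w\in C(\tM): w\circ\gamma-w\in\cV\text{ for all }\gamma\in\Gamma\}.
\]
Since $\Gamma$ is finitely generated, $\cF/(\cV+C(M))$ is finite-dimensional. Composition with $f$ acts on this quotient and splits it as $\mathcal E_{>}\oplus\mathcal E_{\le}$, according to whether the eigenvalues have modulus $>1$ or $\le1$. The next lemma is a variant of the construction of Franks' semiconjugacy~\cite{Franks}.

\begin{lemma}\label{lem:split}
\begin{enumerate}
\item A basis of $\mathcal E_{>}$ can be represented by a vector $\mathbf w$ of functions that are constant along stable leaves and satisfy $\mathbf w\circ f=A\mathbf w$ modulo $\cV$, where $A$ is an expanding matrix.
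\item Let $w\in\cF$ represent a class in $\mathcal E_{\le}$ and let $r>0$. There is $C$ such that, for all $x\in\tM$ and $j\ge0$, some $P\in\cV$ satisfies $|w\circ f^j-P|\le C(1+j)^C$ on $\tB(x,r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Represent a basis of either summand by a vector $\mathbf w$. Then $\mathbf w\circ f=A\mathbf w+\mathbf u$ modulo $\cV$, where $\mathbf u$ is $\Gamma$-invariant and hence bounded.

For $\mathcal E_{>}$, adding $\sum_{j\ge0}A^{-j-1}\mathbf u\circ f^j$ to $\mathbf w$ makes $\mathbf u=0$. On pairs $x,x'$ in a common stable leaf, the function $\mathbf w(x)-\mathbf w(x')$ is $\Gamma$-invariant. Therefore
\[
A^n(\mathbf w(x)-\mathbf w(x'))=\mathbf w(f^nx)-\mathbf w(f^nx')
\]
stays bounded as $n\to\infty$, and $\mathbf w(x)=\mathbf w(x')$.

For $\mathcal E_{\le}$, we have $\mathbf w\circ f^j=A^j\mathbf w+\sum_{i<j}A^{j-1-i}\mathbf u\circ f^i$ modulo $\cV$, and $\|A^j\|$ grows at most polynomially. By cocompactness, each entry of $\mathbf w$ is within a uniform constant of an element of $\cV$ on each ball of radius $r$. This gives (2).
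\end{proof}

For $\cV=\R$ the quotient is $\operatorname{Hom}(\Gamma,\R)=H^1(M;\R)$. Split it as $\Hs\oplus\Hc\oplus\Hu$, according to whether the eigenvalues of $f^*$ have modulus $<1$, $=1$ or $>1$. After adding a constant, Lemma~\ref{lem:split}(1) gives a map
\begin{equation}\label{eq:Y}
Y\colon\tM\to\R^m,\qquad Y\circ f=AY,\qquad m=\dim\Hu,
\end{equation}
which is constant along stable leaves. For $\xi\in\Hu$ we write $y_\xi$ for the linear combination of the components of $Y$ with periods $\xi$, so that $y_\xi\circ\gamma=y_\xi+\xi(\gamma)$.

If $g$ is a continuous function with periods $\zeta\in\Hc$, then Lemma~\ref{lem:split}(2) applies to both $f$ and $f^{-1}$. By (A1), for $x,x'$ on a common stable or unstable leaf,
\begin{equation}\label{eq:log}
|g(x)-g(x')|\le C\log^C(3+d(x,x')).
\end{equation}

\section{The acyclicity condition}

In this section we turn the topological hypothesis into an inequality on the unstable leaves.

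\begin{definition}
Let $Q$ be a free abelian quotient of $\Gamma$, and let $M_Q$ be the corresponding cover of $M$. We call $Q$ \emph{$2$-acyclic} if $H_2(M_Q;\R)$ is a torsion module over $\R[Q]$.
\end{definition}

Equivalently, the chain complex of $M_Q$ is exact in degree two over the fraction field of $\R[Q]$. Ranks of matrices cannot increase under specialization. So if some $Q$ is $2$-acyclic, then so is the maximal free abelian quotient $Q_0=H_1(M;\Z)/\text{torsion}$.

\emph{From now until Lemma~\ref{lem:nilpotent} inclusive, we assume that $f$ is transitive, that $E^u$ is oriented and has rank two, and that $\Gamma$ has a $2$-acyclic quotient.} The area form of the unstable leaves is denoted by $dS$.

\begin{proposition}\label{prop:inequality}
There are $\zeta\in\Hc$ and $\xi\in\Hu$ with the following property. Let $g$ be continuous with periods $\zeta$, and let $y=y_\xi$. There is $C_0$ such that, for every unstable leaf $W$ and every compactly supported Lipschitz function $h\ge0$ on $W$,
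\begin{equation}\label{eq:iso}
\int_W h\,e^{g\pm y}\,dS\le C_0\int_W|dh|\,e^{g\pm y}\,dS .
\end{equation}
\end{proposition}

We need two lemmas, both proved in Appendix~\ref{app}. The first provides smooth twisted versions of the Ruelle--Sullivan current.

\begin{lemma}\label{lem:forms}
Let $g$ be continuous with periods $\zeta\in\Hc$. There is a linear map $\varphi\mapsto\omega[\varphi]$, from continuous functions on $\tM$ that are constant along stable leaves to smooth closed $2$-forms on $\tM$, such that
\begin{enumerate}
\item $\gamma^*\omega[\varphi]=e^{\zeta(\gamma)}\omega[\varphi\circ\gamma]$ for $\gamma\in\Gamma$;
\item $|\omega[\varphi]|_x\le Ce^{g(x)}\sup_{\tB(x,1)}|\varphi|$;
\item if $\varphi\ge0$, then $\omega[\varphi]|_{E^u_x}\ge c\,e^{g(x)}\bigl(\inf_{\tB(x,1)}\varphi\bigr)\,dS$.
\end{enumerate}
\end{lemma}

The second provides primitives with local bounds.

\begin{lemma}\label{lem:primitive}
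Let $Q$ be $2$-acyclic. There are a nonzero $a=\sum a_\lambda[\lambda]\in\R[Q]$ and a $Q$-equivariant linear map $I$, from closed $2$-forms to $1$-forms on $M_Q$, such that
\[
dI\omega=\sum_{\lambda}a_\lambda\,\lambda^*\omega,
\qquad
|I\omega|_x\le C\sup_{\operatorname{dist}(z,x)\le C}|\omega|_z .
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:inequality}]
Apply Lemma~\ref{lem:primitive} to $Q_0$, and put $\hat a(\theta)=\sum a_\lambda e^{\theta(\lambda)}$ for $\theta\in H^1(M;\R)$. If $\lambda\in Q_0$ is annihilated by $\Hc\oplus\Hu$, then $f_*^n\lambda\to0$ in the lattice $Q_0$, so $\lambda=0$. Thus distinct elements of $Q_0$ define distinct linear forms on $\Hc\oplus\Hu$, and $\hat a$ is not identically zero there.

Choose $\zeta\in\Hc$ such that $\hat a(\zeta+\cdot)$ is not identically zero on $\Hu$. By analyticity, there is $\xi\in\Hu$ with $\hat a(\zeta+\xi)\,\hat a(\zeta-\xi)\ne0$.

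The form $\omega=\omega[e^{\pm y}]$ descends to $M_{Q_0}$ and satisfies $\sum a_\lambda\lambda^*\omega=\hat a(\zeta\pm\xi)\,\omega$. Hence $\omega=d\eta$ with $|\eta|\le Ce^{g\pm y}$, while $\omega\ge c\,e^{g\pm y}dS$ on $W$. Stokes' formula $\int_Wh\,\omega=-\int_Wdh\wedge\eta$ gives~\eqref{eq:iso}.
\end{proof}

\section{Properties and structure of the height function}

We fix $\xi$ and $y$ as in Proposition~\ref{prop:inequality} and call $y$ the \emph{height}. Let $\kappa$ bound the oscillation of $y$ on balls of radius $2$ in $\tM$. We first show that the height has no deep extrema on unstable leaves.

\begin{lemma}\label{lem:ascent}
There are $b,R>0$ such that every $x\in\tM$ is joined, by a path in $B(x,R)\cap\{y>y(x)-b\}$, to a point where $y\ge y(x)+1$. The same holds for $-y$.
\end{lemma}

\begin{proof}
Adding constants to $g$ and $y$ does not affect~\eqref{eq:iso}, so assume $g(x)=y(x)=0$. Let $W=W^u(x)$, $b>\kappa$ and $R>2$. Let $U$ be the component of $x$ in the open set $B(x,R)\cap\{y>-b\}$, and suppose that $y<1$ on $U$. Put
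\[
h=\min\{1,d(\cdot,W\setminus U)\},\qquad \varrho=\exp\bigl(-d(x,\cdot)/2C_0\bigr).
\]
Apply~\eqref{eq:iso} to $h\varrho$ and absorb the term containing $d\varrho$. On the support of $dh$, either $y\le\kappa-b$, or $y\le1$ and $d(x,\cdot)\ge R-1$. Therefore
\[
\int_W h\varrho\,e^{g+y}dS\le 2C_0\Bigl(e^{\kappa-b}\int_W\varrho\,e^g\,dS+e\int_{d(x,\cdot)\ge R-1}\varrho\,e^g\,dS\Bigr).
\]
The left side is bounded below, because $h=1$ on $B(x,1)$. By~\eqref{eq:log} and polynomial growth, the right side tends to zero as $b,R\to\infty$, uniformly in $x$. This is a contradiction for large $b$ and $R$. The argument for $-y$ is identical.
\end{proof}

In particular $\xi\ne0$. Concatenating these paths, we obtain from each $x$ an \emph{ascending ray} in $W^u(x)$. Along it $y>y(x)-b$ and $y\to+\infty$, and it reaches height $y(x)+T$ before leaving $B(x,R(T+1))$. \emph{Descending rays} are defined likewise. Such rays leave every compact set, which gives a coarse minimum principle.

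\begin{corollary}\label{cor:minimum}
If $y>t$ on a Jordan curve in an unstable leaf, then $y>t-b$ inside it. The same holds for $-y$.
\end{corollary}

Next we exclude deep saddles. The counting step adapts the trifurcation argument of Burton and Keane~\cite{BurtonKeane}. Put $b_1=2b+\kappa+10$.

\begin{lemma}\label{lem:connected}
In every unstable leaf and for every $t$, the set $\{y\ge t+b_1\}$ lies in a single component of $\{y>t\}$. The same holds for $-y$.
\end{lemma}

\begin{proof}
A \emph{cross at level $\tau$} is a pair of compact paths $\alpha,\beta$ in an unstable leaf such that
\begin{itemize}
\item $y>\tau-1$ on $\alpha$, and $y\ge\tau+b_1$ at its endpoints;
\item $y<\tau+b+3$ on $\beta$, and $y\le\tau-b_1$ at its endpoints;
\item the intersection number of $\alpha$ and $\beta$ is odd.
\end{itemize}
The intersection number is defined because neither path meets the endpoints of the other.

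\emph{Step 1: if the lemma fails, there is a cross.} Let $p,q$ have height at least $t+b_1$ and lie in different components of $\{y>t\}$ in one leaf. Let $\tau\le t$ be the supremum of those $s$ for which they lie in one component of $\{y>s\}$. Join them by a path $\alpha$ in $\{y>\tau-1\}$.

Identify the leaf with $\R^2$. Choose a smooth function $v$ with $|v-y|<1/3$, and a regular value $s_0$ with $|s_0-\tau-2|<1/3$. Then $p$ and $q$ lie in different components of $\{v>s_0\}$, so some component of $\{v=s_0\}$ separates them. On it $y<\tau+3$. By Corollary~\ref{cor:minimum} it is not a circle, so it is a properly embedded line, and its intersection number with $\alpha$ is odd.

Take a long arc of this line that contains all its intersections with $\alpha$ and whose ends are at distance greater than $R(b_1+4)$ from $\alpha$. Prolong both ends along descending rays until height $\tau-b_1$. The prolongations miss $\alpha$, so the resulting path $\beta$ forms a cross with $\alpha$.

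\emph{Step 2: there are no crosses.} Stable holonomy preserves $y$, and deck transformations shift it by constants. So if one cross exists, then by (A2), (A3) and compactness there is $R_1\ge1$ such that every unstable ball of radius $R_1$ contains a cross.

Fix $x$, and let $V(r)$ be the area of $B(x,r)$. For $r>R_1$, this ball contains $n\ge c\,V(r-R_1)$ pairwise disjoint crosses $(\alpha_i,\beta_i)$, at levels $\tau_i$. Let $Z$ be a maximal $1$-separated subset of the sphere $\{d(x,\cdot)=r\}$. Then
\[
\#Z\le C\bigl(V(r+1)-V(r-1)\bigr).
\]
Prolong both ends of each $\alpha_i$ along ascending rays until they hit the sphere, and then to a point of $Z$ by a path of length at most $1$. On the added parts,
\[
y>\tau_i+b_1-b-\kappa>\tau_i+b+3 .
\]
Regard the prolonged paths as the $n$ edges of an abstract graph with vertex set $Z$.

Suppose this graph has a cycle, and let $\ell$ be the corresponding closed curve. Among the edges of the cycle, let $j$ have the least level. Prolong $\beta_j$ by two descending rays to a proper bi-infinite path $\hat\beta$. On these rays $y<\tau_j-1$, so they miss $\ell$. The path $\beta_j$ misses the added parts of $\ell$, by the height estimate, and it misses $\alpha_i$ for $i\ne j$. Hence $\ell$ has odd intersection number with $\hat\beta$, which is impossible in the plane.

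The graph is thus a forest, and $n\le\#Z$. This gives $V(r+1)\ge(1+c)V(r-R_1)$ for all $r>R_1$, contradicting polynomial growth.
\end{proof}

These two lemmas allow us to dispense with the auxiliary class $\zeta$. The last step of the next proof is the valuation criterion familiar from~\cite{BieriRenz}.

\begin{proposition}\label{prop:acyclic}
The quotient $Q=\xi(\Gamma)\subset\R$ is $2$-acyclic.
\end{proposition}

\begin{proof}
For $x\in\tM$, put $t=y(x)+b+1$. Take the component of $\{y>t\}$ in $W^u(x)$ that contains the nonempty set $\{y\ge t+b_1\}$, and add the interiors of all Jordan curves lying in that component. The resulting open set $U_x$ is connected and simply connected, hence contractible. By Corollary~\ref{cor:minimum}, $y>y(x)+1$ on $U_x$.

Give $\mathcal R=\{(x,z):z\in W^u(x)\}$ the topology defined by the holonomies in (A2). The subset $\mathcal R'=\{(x,z):z\in U_x\}$ is $\Gamma$-invariant. It is also open: membership is witnessed by a compact path, and possibly a Jordan curve, on which strict inequalities for $y$ hold.

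By (A2), the projections of $\mathcal R/\Gamma$ and $\mathcal R'/\Gamma$ to $M$ are Serre microfibrations, that is, homotopies of discs can be lifted for a short time. A Serre microfibration with weakly contractible fibers is a Serre fibration~\cite[Lemma~2.2]{Weiss}. So $\mathcal R'/\Gamma$ has a section, and this section is homotopic in $\mathcal R/\Gamma$ to the diagonal. We obtain a continuous map $\Phi\colon\tM\to\tM$ that commutes with $\Gamma$, is equivariantly homotopic to the identity, and satisfies $y\circ\Phi\ge y+1$.

Triangulate $M$, and use lifted simplices as an $\R[Q]$-basis of the chain complex of $M_Q$. Subdivision and simplicial approximation of $\Phi^k$ give an $\R[Q]$-linear chain map $\Psi$ that induces the identity on homology and raises heights by at least $k-C$. For large $k$, the matrix entries of $\Psi$ involve only positive elements of $Q$, so $\det(1-\Psi)\ne0$ in each degree. Over the fraction field, $1-\Psi$ is then a chain isomorphism inducing zero on homology. Hence this homology vanishes.
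\end{proof}

\section{Proof of the main theorem}

In Section~\ref{sec:second} we construct a function that controls distances within level sets of the height. In Section~\ref{sec:product} we use it to verify the hypotheses of Proposition~\ref{prop:recognition}.

\subsection{A second coordinate}\label{sec:second}

\begin{proposition}\label{prop:second}
There are $N\ge1$ and a continuous function $w$ on $\tM$ such that
\begin{enumerate}
\item for each $\gamma\in\Gamma$, the function $w\circ\gamma-w$ is a polynomial in $y$ of degree less than $N$;
\item $d(p,q)\le C(1+|w(p)-w(q)|)$ whenever $p$ and $q$ lie in one unstable leaf and $y(p)=y(q)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: construction of $w$.} Apply Lemma~\ref{lem:forms} with $g=0$, and Lemma~\ref{lem:primitive} with $Q=\xi(\Gamma)$. For a continuous function $\varphi\colon\R\to\R$, put
\[
\omega\{\varphi\}=\omega[\varphi\circ y],\qquad
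\eta\{\varphi\}=I\omega\{\varphi\},\qquad
(a\varphi)(t)=\sum_\lambda a_\lambda\varphi(t+\lambda).
\]
On $\tM$ these forms satisfy $d\eta\{\varphi\}=\omega\{a\varphi\}$ and
\begin{equation}\label{eq:eta}
\gamma^*\eta\{\varphi\}=\eta\{\varphi(\cdot+\xi(\gamma))\},\qquad
|\eta\{\varphi\}|_x\le C\sup_{|t-y(x)|\le C}|\varphi(t)|.
\end{equation}
We may multiply $a$ and $I$ by $[\lambda_0]-[0]$, for some nonzero $\lambda_0\in Q$, and by a scalar. So we may assume that $\sum a_\lambda e^{\lambda t}=t^N+O(t^{N+1})$ with $N\ge1$. Then $a$ annihilates polynomials of degree less than $N$.

For $0<\delta\le1$, let $\psi(t)=e^{-\delta|t|}$, and let $\varphi_\pm$ be the $N$-fold primitive of $\psi$ that decays at $\pm\infty$. The difference $\pi=\varphi_+-\varphi_-$ is a polynomial of degree less than $N$, so $a\varphi_+=a\varphi_-$. Taylor's formula gives $|a\varphi_\pm-\psi|\le C\delta\psi$, with $C$ independent of $\delta$. Fix $\delta$ so that $a\varphi_\pm\ge\psi/2$.

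The $1$-forms $\theta_\tau=\eta\{\pi(\cdot-\tau)\}$ are closed and are polynomial in $\tau$ of degree less than $N$. They satisfy $\gamma^*\theta_{\tau+\xi(\gamma)}=\theta_\tau$. Fix $o\in\tM$ and define
\[
F_\tau(x)=\int_o^x\theta_\tau,\qquad w(x)=F_{y(x)}(x).
\]
Then $w(\gamma x)-w(x)=F_{y(x)+\xi(\gamma)}(\gamma o)$, which proves (1).

\emph{Step 2: a region between $p$ and $q$.} Let $p,q$ lie in the unstable leaf $W$, with $y(p)=y(q)=\tau$. All our estimates are unchanged by translations of the height, so we take $\tau=0$ and write $F=F_0$. Let $T>\kappa+1$ be a constant to be fixed below. Until then, only constants marked with $T$ depend on it.

Follow ascending rays from $p$ and $q$ up to height $T+b_1$, and join the two endpoints in $\{y>T\}$, using Lemma~\ref{lem:connected}. Do the same downwards. This gives a loop
\[
\ell\subset B(p,r_T)\cup B(q,r_T)\cup\{|y|>T\}.
\]
We may assume $d(p,q)>2r_T+6$. Let $D$ be the complement of the unbounded component of $W\setminus\ell$. It is compact, its boundary lies in $\ell$, and $\ell$ is null-homotopic in every neighborhood of $D$.

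For $r_T<s<d(p,q)-r_T$, the image of $\ell$ under the map $(d(p,\cdot),y)\colon W\to\R^2$ winds once around $(s,0)$. Hence $D$ contains a point of height $0$ at distance $s$ from $p$. Put
\[
\Sigma=\{z\in W: d(z,D)\le1,\ |y(z)|\le1\},
\]
and let $n$ be the largest cardinality of a $1$-separated subset of $\Sigma$. We have shown that
\begin{equation}\label{eq:n}
n\ge d(p,q)-2r_T-1 .
\end{equation}

\emph{Step 3: Stokes' formula.} Since $y$ is uniformly continuous, there is a function $\chi\colon W\to[0,1]$, with uniformly bounded Lipschitz constant, equal to $1$ on $\{y\ge1\}$ and to $0$ on $\{y\le-1\}$. By~\eqref{eq:eta}, the form $\eta=\chi\,\eta\{\varphi_+\}+(1-\chi)\,\eta\{\varphi_-\}$ on $W$ satisfies
\[
|\eta|\le C\psi(y),\qquad d\eta=\omega\{a\varphi_+\}+d\chi\wedge dF .
\]
Moreover $\omega\{a\varphi_+\}\ge c\,\psi(y)\,dS$. Let
\[
h=\max\{0,1-d(\cdot,D)\},\qquad \varrho=e^{-\varepsilon d(\cdot,\Sigma)} .
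\]
Note that $\varrho=1$ on the support of $h\,d\chi$. Expand $\int_Wd(h\varrho\,\eta)=0$, and fix $\varepsilon$ small enough to absorb the term containing $d\varrho$. This choice is independent of $T$, and gives
\begin{equation}\label{eq:stokes}
\int_Wh\varrho\,\psi(y)\,dS\le C\int_W|dh|\,\varrho\,\psi(y)\,dS+C\Bigl|\int_Wh\,d\chi\wedge dF\Bigr| .
\end{equation}

Let $E=B(p,r_T+3)\cup B(q,r_T+3)$. A point of $\Sigma\setminus E$ is at distance at least $2$ from $\ell$, so the unit ball around it lies in $D$. Thus the left side of~\eqref{eq:stokes} is at least $cn-C_T$.

The form $dh$ is supported within distance $1$ of $\ell$, so $|y|\ge T-\kappa$ on its support outside $E$. By polynomial growth, $\int_W\varrho\,dS\le Cn$. Thus the first term on the right of~\eqref{eq:stokes} is at most $C_T+Ce^{-\delta T}n$. We now fix $T$ so large that the last expression can be absorbed, and obtain
\[
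n\le C+C\Bigl|\int_Wh\,d\chi\wedge dF\Bigr|=C+C\Bigl|\int_W(F-F(p))\,dh\wedge d\chi\Bigr| .
\]
The form $dh\wedge d\chi$ is bounded and supported in $E$, and $|dF|\le C$ on $E$ by~\eqref{eq:eta}. Hence $n\le C(1+|F(q)-F(p)|)$. Since $F(p)=w(p)$ and $F(q)=w(q)$, statement (2) follows from~\eqref{eq:n}.
\end{proof}

The function $w$ need not be constant along stable leaves, so we correct it. Let $\cV$ be the space of functions that are polynomials of degree at most $N$ in the components of $Y$. Then $w\in\cF$. By Lemma~\ref{lem:split} we can write $w=w^++w^0$, where $w^+\in\cF$ is constant along stable leaves and $w^0$ represents a class in $\mathcal E_{\le}$. The map
\[
G=(Y,w^+)\colon\tM\to\R^{m+1}
\]
is constant along stable leaves. We show that it is proper along unstable leaves.

\begin{proposition}\label{prop:proper}
For every compact $K\subset\tM$ and every $L>0$ there is $r$ with the following property: if $p\in K$, $q\in W^u(p)$ and $|G(q)|\le L$, then $d(p,q)<r$.
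\end{proposition}

\begin{proof}
Constants in this proof may depend on $K$ and $L$. Moving $p$ a bounded distance along an ascending or descending ray, and enlarging $K$, we may assume $y(p)=y(q)$.

Restriction of $\cV$ to a large enough compact set is injective. Choose $r_0>1$ such that every ball of radius $r_0$ contains a $\Gamma$-translate of that set. Since $\Gamma$ acts on $Y$ by translations, we get
\begin{equation}\label{eq:poly}
|P(z)|\le C\bigl(1+|Y(z)-Y(x)|\bigr)^N\sup_{\tB(x,r_0)}|P|
\end{equation}
for all $P\in\cV$ and $x,z\in\tM$. Choose $r_1\ge r_0$ such that $f^{-1}\tB(x,r_0)\subset\tB(f^{-1}x,r_1)$ for all $x$.

Put $p_j=f^{-j}p$ and $q_j=f^{-j}q$, and take $k\le C\log(2+d(p,q))$ with $d(p_k,q_k)\le1$. By Lemma~\ref{lem:split}(2), there are $P_j\in\cV$ with
\[
|w^0\circ f^j-P_j|\le C(1+j)^C\quad\text{on }\tB(p_j,r_1).
\]
Then $P_j-P_{j+1}\circ f^{-1}\in\cV$ is bounded by $C(1+j)^C$ on $\tB(p_j,r_0)$. By~\eqref{eq:Y}, the vectors $Y(q_j)-Y(p_j)=A^{-j}(Y(q)-Y(p))$ are bounded. So~\eqref{eq:poly} gives
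\[
|P_j(q_j)-P_{j+1}(q_{j+1})|\le C(1+j)^C .
\]
It also gives $|P_0(q)|\le C$, because $w^0$ is bounded near $K$. Finally, $|w^0(q)-P_k(q_k)|\le C(1+k)^C$. Summing over $j<k$, we find $|w^0(q)|\le C\log^C(3+d(p,q))$.

Both $w(p)$ and $w^+(q)$ are bounded. Proposition~\ref{prop:second} therefore yields $d(p,q)\le C\log^C(3+d(p,q))$, which bounds $d(p,q)$.
\end{proof}

\subsection{Global product structure and the fundamental group}\label{sec:product}

\begin{lemma}\label{lem:product}
The diffeomorphism $f$ has global product structure.
\end{lemma}

\begin{proof}
Let $\sigma,\upsilon\colon[0,1]\to\tM$ be an unstable and a stable path with a common origin. We claim that they span a \emph{rectangle}: a continuous map $H\colon[0,1]^2\to\tM$ with $H(\cdot,0)=\sigma$ and $H(0,\cdot)=\upsilon$, such that each $H(\cdot,t)$ is an unstable path and each $H(s,\cdot)$ is a stable path.

Suppose $H$ has been constructed up to time $t$. Then $H(s,t)\in W^u(\upsilon(t))$ and $G(H(s,t))=G(\sigma(s))$. By Proposition~\ref{prop:proper}, $H(\cdot,t)$ lies in $B(\upsilon(t),r)$, with $r$ independent of $t$. By (A2), $H$ extends for an additional time that is independent of $t$. This proves the claim.

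The passage from rectangles to a product is standard; compare~\cite{BlumenthalHebda}. As the leaves are simply connected, $H(1,1)$ depends only on the endpoints of $\sigma$ and $\upsilon$. This defines a local homeomorphism $W^u(x)\times W^s(x)\to\tM$. It maps each slice homeomorphically onto a leaf, the inverse being holonomy along the reversed path. Hence it evenly covers every product box. It is therefore a covering of $\tM$, and so a homeomorphism.
\end{proof}

\begin{lemma}\label{lem:nilpotent}
The group $\Gamma$ is nilpotent.
\end{lemma}

\begin{proof}
The group $\Gamma$ acts on $Y$ by translations, and it fixes $w^+$ modulo $\cV$. So it acts on the finite-dimensional space $\cV+\R w^+$ by unipotent triangular matrices. It suffices to show that this action is faithful.

Suppose $\gamma$ acts trivially, so that $G\circ\gamma=G$. By Lemma~\ref{lem:product}, the space of stable leaves is a plane, on which $\gamma$ acts preserving orientation. By Proposition~\ref{prop:proper}, $G$ induces a proper map on this plane, so the orbits of $\gamma$ are bounded. An orientation-preserving homeomorphism of the plane with a bounded orbit has a fixed point~\cite{Brouwer}. Thus $\gamma$ preserves a stable leaf. Stable leaves in $M$ are simply connected, so $\gamma=1$.
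\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
An infranilmanifold is finitely covered by a nilmanifold, and a nilmanifold fibers over the circle. So (1) implies (2).

A finite cover of a mapping torus is a mapping torus, so in (2) we may assume that the rank-two bundle is orientable on the cover. The infinite cyclic cover given by the fibration is homotopy equivalent to a closed manifold. So (2) implies (3).

Assume (3), and let $M'$ be the finite cover in question. Replacing $f$ by $f^{-1}$ if necessary, the rank-two bundle is $E^u$. By (A3), an iterate of $f$ lifts to a transitive Anosov diffeomorphism of $M'$. A finite-dimensional module over $\R[\Z]$ is torsion, so $\pi_1(M')$ has a $2$-acyclic quotient. By Lemmas~\ref{lem:product} and~\ref{lem:nilpotent}, the two foliations of $\tM$ form a product and $\pi_1(M')$ is nilpotent. Proposition~\ref{prop:recognition}, applied to $f$ on $M$, gives (1).
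\end{proof}

\subsection{Manifolds without transitive Anosov diffeomorphisms}\label{sec:without}

\begin{corollary}\label{cor:five}
Let $M$ be a closed connected $5$-manifold with a finite cover that fibers over the circle. Every transitive Anosov diffeomorphism of $M$ is topologically conjugate to a hyperbolic affine automorphism of a flat manifold.
\end{corollary}

\begin{proof}
The diffeomorphism has codimension one or two. It is algebraic by~\cite{Franks,Newhouse} in the first case and by Theorem~\ref{thm:main} in the second. A nilmanifold of dimension at most five that admits an Anosov automorphism is a torus~\cite{LauretWill}.
\end{proof}

\begin{example}
Let $X$ be any closed connected smooth $4$-manifold that is not homotopy equivalent to a flat manifold. Then no mapping torus of $X$, and in particular not $X\times S^1$, carries a transitive Anosov diffeomorphism. Indeed, otherwise Corollary~\ref{cor:five} would make $X$ aspherical with virtually abelian fundamental group.
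\end{example}

Condition (3) of Theorem~\ref{thm:main} can also be checked when no fibration is available. For instance, it gives a classification in codimension two for the fundamental groups considered by Hirsch~\cite{Hirsch}.

\begin{corollary}
Let $M$ be closed and connected, with $\pi_1(M)$ infinite and virtually polycyclic and with $\pi_2(M)\otimes\R$ finite-dimensional. Every transitive Anosov diffeomorphism of $M$ of codimension two is algebraic.
\end{corollary}

\begin{proof}
Pass to a finite cover on which the rank-two bundle is orientable and whose fundamental group maps onto $\Z$ with poly-$\Z$ kernel $\Lambda$. For the associated cyclic cover $M_\Z$, Hopf's exact sequence
\[
\pi_2(M)\otimes\R\to H_2(M_\Z;\R)\to H_2(\Lambda;\R)
\]
shows that the middle term is finite-dimensional.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BieriRenz} R.~Bieri and B.~Renz, \emph{Valuations on free resolutions and higher geometric invariants of groups}, Comment. Math. Helv. \textbf{63} (1988).

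\bibitem{BlumenthalHebda} R.~Blumenthal and J.~Hebda, \emph{De Rham decomposition theorems for foliated manifolds}, Ann. Inst. Fourier \textbf{33} (1983).

\bibitem{BrinManning} M.~Brin and A.~Manning, \emph{Anosov diffeomorphisms with pinched spectrum}, Lecture Notes in Math. \textbf{898}, Springer, 1981.

\bibitem{Brouwer} L.~E.~J.~Brouwer, \emph{Beweis des ebenen Translationssatzes}, Math. Ann. \textbf{72} (1912).

\bibitem{BurtonKeane} R.~Burton and M.~Keane, \emph{Density and uniqueness in percolation}, Comm. Math. Phys. \textbf{121} (1989).

\bibitem{Dere} J.~Der\'e, \emph{A new method for constructing Anosov Lie algebras}, Trans. Amer. Math. Soc. \textbf{368} (2016); arXiv:1312.2872.

\bibitem{Franks} J.~Franks, \emph{Anosov diffeomorphisms}, Proc. Sympos. Pure Math. \textbf{14}, Amer. Math. Soc., 1970.

\bibitem{Ghys} \'E.~Ghys, \emph{Holomorphic Anosov systems}, Invent. Math. \textbf{119} (1995).

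\bibitem{GogolevLafont} A.~Gogolev and J.-F.~Lafont, \emph{Aspherical products which do not support Anosov diffeomorphisms}, Ann. Henri Poincar\'e \textbf{17} (2016); arXiv:1511.00261.

\bibitem{GogolevHertz} A.~Gogolev and F.~Rodriguez Hertz, \emph{Manifolds with higher homotopy which do not support Anosov diffeomorphisms}, Bull. Lond. Math. Soc. \textbf{46} (2014); arXiv:1212.4514.

\bibitem{Gromov} M.~Gromov, \emph{Groups of polynomial growth and expanding maps}, Publ. Math. IH\'ES \textbf{53} (1981).

\bibitem{Hammerlindl} A.~Hammerlindl, \emph{Polynomial global product structure}, Proc. Amer. Math. Soc. \textbf{142} (2014).

\bibitem{Hirsch} M.~Hirsch, \emph{Anosov maps, polycyclic groups, and homology}, Topology \textbf{10} (1971).

\bibitem{KatokHasselblatt} A.~Katok and B.~Hasselblatt, \emph{Introduction to the modern theory of dynamical systems}, Cambridge Univ. Press, 1995.

\bibitem{LauretWill} J.~Lauret and C.~Will, \emph{Nilmanifolds of dimension $\le8$ admitting Anosov diffeomorphisms}, Trans. Amer. Math. Soc. \textbf{361} (2009).

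\bibitem{Manning} A.~Manning, \emph{There are no new Anosov diffeomorphisms on tori}, Amer. J. Math. \textbf{96} (1974).

\bibitem{Nekrashevych} V.~Nekrashevych, \emph{Locally connected Smale spaces, pinched spectrum, and infra-nilmanifolds}, Adv. Math. \textbf{374} (2020).

\bibitem{Neofytidis} C.~Neofytidis, \emph{Anosov diffeomorphisms on Thurston geometric $4$-manifolds}, arXiv:1912.01583.

\bibitem{Newhouse} S.~Newhouse, \emph{On codimension one Anosov diffeomorphisms}, Amer. J. Math. \textbf{92} (1970).

\bibitem{Patterson} S.~J.~Patterson, \emph{The limit set of a Fuchsian group}, Acta Math. \textbf{136} (1976).

\bibitem{Plante} J.~Plante, \emph{Foliations with measure preserving holonomy}, Ann. of Math. \textbf{102} (1975).

\bibitem{RuelleSullivan} D.~Ruelle and D.~Sullivan, \emph{Currents, flows and diffeomorphisms}, Topology \textbf{14} (1975).

\bibitem{Shub} M.~Shub, \emph{Endomorphisms of compact differentiable manifolds}, Amer. J. Math. \textbf{91} (1969).

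\bibitem{Smale} S.~Smale, \emph{Differentiable dynamical systems}, Bull. Amer. Math. Soc. \textbf{73} (1967).

\bibitem{Spatzier} R.~Spatzier, \emph{On the work of Zhiren Wang on rigidity in dynamics}, arXiv:2512.24444.

\bibitem{Sullivan} D.~Sullivan, \emph{Cycles for the dynamical study of foliated manifolds and complex manifolds}, Invent. Math. \textbf{36} (1976).

\bibitem{Weil} A.~Weil, \emph{Sur les th\'eor\`emes de de Rham}, Comment. Math. Helv. \textbf{26} (1952).

\bibitem{Weiss} M.~Weiss, \emph{What does the classifying space of a category classify?}, Homology Homotopy Appl. \textbf{7} (2005).

\bibitem{Zhang} J.~Zhang, \emph{Codimension-one holomorphic Anosov diffeomorphisms}, arXiv:2609.37695.

\end{thebibliography}

\appendix

\section{Construction of the twisted forms and their primitives}\label{app}

This appendix proves Lemmas~\ref{lem:forms} and~\ref{lem:primitive}.

\subsection{Twisted transverse measures}

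We use a weighted form of Plante's construction of transverse measures~\cite{Plante}, with exponential damping as in~\cite{Patterson}. The associated current~\cite{RuelleSullivan} is then smoothed as in~\cite{Sullivan}.

\begin{proof}[Proof of Lemma~\ref{lem:forms}]
Fix a stable leaf $L$ and a point $o\in L$. For $0<\varepsilon\le1$, define a measure on each unstable leaf $W$ by
\[
\mu_\varepsilon=c_\varepsilon\sum_{\gamma\in\Gamma}\ \sum_{z\in L,\ \gamma z\in W}e^{\zeta(\gamma)-\varepsilon d(o,z)}\,\delta_{\gamma z}.
\]
Consider the terms for which $\gamma z$ lies in a given small unstable disc. Each such $z$ determines $\gamma$, these points $z$ are uniformly separated in $L$, and $\zeta(\gamma)=-g(z)+O(1)$. By~\eqref{eq:log} and polynomial growth, $\mu_\varepsilon$ is locally finite. Choose $c_\varepsilon$ so that one fixed small open unstable disc has mass $1$.

By construction, $\mu_\varepsilon(\gamma X)=e^{\zeta(\gamma)}\mu_\varepsilon(X)$. Holonomy along stable paths of length at most $l$ changes $\mu_\varepsilon$ by a factor between $e^{-\varepsilon l}$ and $e^{\varepsilon l}$.

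By (A3), a compact subset of an unstable leaf is covered by finitely many pieces, each of which is carried into a prescribed open unstable disc by a holonomy and a deck transformation. So the measures $\mu_\varepsilon$ are bounded above on compact sets and below on nonempty open sets, uniformly in $\varepsilon$. Along a sequence $\varepsilon\to0$ they converge weakly on the fixed disc, and hence on every unstable leaf. The limit $\mu$ is invariant under stable holonomy, has full support, and satisfies $\mu(\gamma X)=e^{\zeta(\gamma)}\mu(X)$.

If $\varphi$ is constant along stable leaves, then $\varphi\mu$ is again holonomy invariant. The stable foliation is cooriented, so $\varphi\mu$ defines a closed current of degree two, that is, a closed $2$-form with measure coefficients. It can be written as $\varphi\,\nu\,\bar\mu$. Here $\nu$ is the continuous unit $2$-form with kernel $E^s$ that is positive on $E^u$, and $\bar\mu$ is locally the integral of stable volume with respect to $\mu$. The $\bar\mu$-mass of a ball of fixed radius about $x$ is comparable to $e^{g(x)}$.

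Choose smooth vector fields $X_1,\dots,X_k$ spanning $TM$, and let $\phi_v=\exp(v_1X_1)\circ\dots\circ\exp(v_kX_k)$ act on $\tM$. Let $\rho\ge0$ be a smooth function with small support near $0\in\R^k$ and with $\rho(0)>0$. Define
\[
\omega[\varphi]=\int_{\R^k}\phi_v^*(\varphi\,\nu\,\bar\mu)\,\rho(v)\,dv .
\]
This form is closed, and it satisfies (1) because $\phi_v$ commutes with $\Gamma$. Since $v\mapsto\phi_v(x)$ is a submersion, the form is smooth, and
\[
\omega[\varphi]_x=\int k(x,z)\,\varphi(z)\,d\bar\mu(z)
\]
for a bounded continuous $\Gamma$-invariant kernel $k$ supported where $z\in\tB(x,1)$. This gives (2).

For small $v$, the plane $D\phi_v(E^u_x)$ is positively transverse to $E^s$. So $k(x,z)$ is nonnegative on $E^u_x$, and it is bounded below there when $z$ is close to $x$. This gives (3).
\end{proof}

\subsection{Primitives with local bounds}

We keep track of supports in Weil's proof of the de Rham theorem~\cite{Weil}.

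\begin{proof}[Proof of Lemma~\ref{lem:primitive}]
Cover $M$ by finitely many small convex balls, and choose a subordinate partition of unity. Lift both to $M_Q$, obtaining $\{U_i\}$ and $\{\rho_i\}$. The chain complex $(C_*,\partial)$ of the nerve is free and finitely generated over $\R[Q]$, and it computes $H_*(M_Q;\R)$.

This complex is exact in degree two over the fraction field. Clearing denominators, we find $a\ne0$ and $\R[Q]$-linear maps $K_1\colon C_1\to C_2$ and $K_2\colon C_2\to C_3$ with
\[
a=K_1\partial+\partial K_2\quad\text{on }C_2 .
\]

Given a closed $2$-form $\omega$, let $\eta_i$ be its radial primitive on $U_i$. On $U_i\cap U_j$ write $\eta_j-\eta_i=du_{ij}$, where $u_{ij}$ vanishes at an equivariantly chosen point of the intersection. The constants $u_{jk}-u_{ik}+u_{ij}$ form a $2$-cocycle $z(\omega)$ on the nerve. All these objects depend linearly and equivariantly on $\omega$, and are bounded in terms of the values of $|\omega|$ nearby.

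Let $\eta_i'$ and $u_{ij}'$ be the corresponding objects for $\omega'=\sum a_\lambda\lambda^*\omega$. Then
\[
z(\omega')=z(\omega)\circ a=z(\omega)\circ K_1\circ\partial .
\]
So $z(\omega')$ is the coboundary of $s=z(\omega)\circ K_1$, and the functions $u'_{ij}-s_{ij}$ form a \v Cech cocycle. Hence the forms
\[
I\omega=\eta_i'-d\Bigl(\sum_l\rho_l\,(u'_{li}-s_{li})\Bigr)\quad\text{on }U_i
\]
agree on overlaps and define a primitive of $\omega'$. The map $I$ is linear and equivariant. The matrix of $K_1$ involves only finitely many elements of $Q$, which gives the local bound.
\end{proof}

\end{document}
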